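\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{proposition}{section}
\numberwithin{lemma}{section}
\numberwithin{corollary}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbf{R}}
\DeclareMathOperator*{\avg}{avg}
\begin{document}
\title{Nonexistence of smooth solutions to the $\sigma_k$-Yamabe problem
on closed manifolds with negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Throughout, $M$ is a closed connected manifold of dimension $n\geq3$, and all
metrics are smooth. The Schouten tensor of a metric $g$ is the case $t=1$ of
\[
A^t_g=\frac1{n-2}\Big(Ric-\frac{t}{2(n-1)}Rg\Big),
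\]
and is denoted by $A_g$. Our results are easiest to state for its determinant.

\begin{theorem}\label{det}
Among the metrics on $M$ with negative definite Schouten tensor there is a set,
open and dense in the $C^2$ topology, no member of which is conformal to a
metric $\tilde g$ with
\[
\det(A_{\tilde g})=\mbox{constant}.
\]
\end{theorem}

A hyperbolic metric has $A_g=-g/2$, so we obtain

\begin{corollary}
For every $\epsilon>0$, every closed hyperbolic $n$-manifold, $n\ge3$, carries a
metric with sectional curvatures in $(-1-\epsilon,-1+\epsilon)$ whose conformal
class contains no metric with $\det(A)$ constant.
\end{corollary}

Nonexistence occurs for all the elementary symmetric functions $\sigma_k$ with
$k\geq2$, and for every prescribed curvature function. We need some notation.

\begin{definition}
Let $\Gamma_k^+$ be the cone of symmetric matrices whose eigenvalues satisfy
$\sigma_1,\dots,\sigma_k>0$, and let $\Gamma_k^-=-\Gamma_k^+$. For fixed $k$ we
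write $\Gamma=\Gamma_k^+$, and we set $F=\sigma_k^{1/k}$ on $\Gamma$ and $F=0$
elsewhere. For symmetric tensors, eigenvalues are taken with respect to a
metric, which appears as a subscript when needed.
\end{definition}

Gursky and Viaclovsky \cite{GV} proved that if $t<1$ and
$A_g^t\in\Gamma_k^-$, then for each smooth $f>0$ exactly one metric
$\tilde g=e^{2w_t}g$ satisfies
\begin{equation}\label{eqt}
F_{\tilde g}(-A^t_{\tilde g})=f.
\end{equation}
(Their $f$ has the opposite sign.) They left open the endpoint $t=1$, and the
behaviour of $w_t$ as $t\to1$. At the endpoint the equation reads
\begin{equation}\label{PDE}
F_g(W_g[w])=fe^{2w},\qquad
W_g[w]=\nabla^2w-dw\otimes dw+\tfrac12|\nabla w|^2g-A_g .
\end{equation}
A continuous function $w$ is a \emph{viscosity subsolution} of (\ref{PDE}) if
$F(W[\varphi])\geq fe^{2w}$ wherever a $C^2$ function $\varphi$ touches $w$ from
above. It is a \emph{viscosity solution} if, in addition,
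$F(W[\varphi])\leq fe^{2w}$ wherever $\varphi$ touches $w$ from below.

Let $\mathcal A_k$ be the set of metrics which are conformal to a metric with
$A\in\Gamma_k^-$. It is open in the $C^2$ topology. Let $\mathcal S_{k,f}$ be
the set of $g\in\mathcal A_k$ for which (\ref{PDE}) has a smooth solution. Let
$\mathcal N_{k,f}$ be the interior, in the $C^2$ topology, of the set of
$g\in\mathcal A_k$ for which (\ref{PDE}) has no viscosity solution of class
$C^1$. All three sets are unions of conformal classes. Our main result is

\begin{theorem}\label{main}
Let $2\leq k\leq n$.
\begin{itemize}
\item[(i)] For every smooth $f>0$ and every $\alpha\in(0,1)$, the set
$\mathcal N_{k,f}$ is dense in $\mathcal A_k$ in the $C^{1,\alpha}$ topology.
\item[(ii)] If $k\geq3$, then for every smooth $f>0$ the set $\mathcal S_{k,f}$
lies in the $C^2$ closure of $\mathcal N_{k,f}$. In particular
$\mathcal S_{k,f}$ is nowhere dense in the $C^2$ topology.
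\item[(iii)] Every $g\in\mathcal A_k$ belongs to $\mathcal N_{k,f}$ for some
smooth $f>0$.
\end{itemize}
\end{theorem}

Thus for each $k\geq2$ the theorem of \cite{GV} fails at $t=1$ on every manifold
on which its hypothesis can be met. The topology in (ii) cannot be replaced by
$C^{2,\alpha}$ for any $\alpha>0$: the linearized operator at a smooth solution
is invertible \cite[Corollary 2.1]{GV}, so $\mathcal S_{k,f}$ is open in the
$C^{2,\alpha}$ topology.

The next theorem describes what remains true at the endpoint.

\begin{theorem}\label{limit}
Let $2\leq k\leq n$, let $A_g\in\Gamma_k^-$, and let $f>0$ be smooth. Every
Lipschitz viscosity solution of (\ref{PDE}) is smooth outside a closed set of
measure zero. As $t\uparrow1$ the functions $w_t$ decrease to the largest
viscosity solution $w_1$, which is Lipschitz. The convergence is uniform on $M$,
and takes place in $C^\infty_{loc}$ outside a closed set of measure zero. If
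$g\in\mathcal N_{k,f}$, then $\|w_t\|_{C^{1,\alpha}}\to\infty$ for every
$\alpha\in(0,1)$.
\end{theorem}

Local counterexamples to the $C^2$ estimate for (\ref{PDE}) were given by Sheng,
Trudinger and Wang \cite{STW}; the lack of a global one is pointed out in
\cite[Section 10]{Vsurvey}. Li and Nguyen \cite{LN} obtained a Lipschitz
viscosity solution from the estimates of \cite{GV}, and asked whether, for
constant $f$, there is a manifold with $A_g\in\Gamma_k^-$ on which such a
solution is not $C^2$. Theorem \ref{main} answers this question. For the
related Loewner--Nirenberg problem on Euclidean domains, the solution is known
not to be $C^1$ on annuli \cite{LN} and, more generally, when the boundary is
disconnected \cite{LNX}. See \cite{DN} for the structure of such singularities,
\cite{FG} for further topological obstructions, and \cite{WWu} for smoothness
on convex domains. These obstructions come from the topology of the domain and
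the behaviour at its boundary. In our setting there is no boundary, a smooth
admissible metric exists, and the singularity is produced in a small ball.

Partial regularity was proved by J.~Wu \cite{JWu} for $k>n/2$: for a limit of
the $w_t$, and for all Lipschitz solutions if $k=n$ or the metric is conformally
flat. The range $k\leq n/2$ is posed there as a problem. Theorem \ref{limit}
removes these restrictions.

To prove Theorem \ref{main} we force every solution to be uniformly close to a
function with a crease which cannot be smoothed. Section \ref{obstruction}
shows why such a crease excludes $C^1$ solutions. Section \ref{corrugation}
adjusts the curvature by rapidly oscillating perturbations of the metric, and
Section \ref{barriers} constructs the crease. These are combined in Section
\ref{proofmain}. Theorem \ref{limit} is proved in Section \ref{prooflimit}, and
Section \ref{remarks} lists what is left open.

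\section{Ellipticity}\label{ellipticity}
From now on $2\leq k\leq n$. The following facts are standard
(\cite{Garding}, \cite{CNS}). The cone $\Gamma$ is open and convex, it contains
the positive definite matrices, and it is a component of $\{\sigma_k>0\}$. The
function $F$ is continuous, it is concave on $\overline\Gamma$, and
$F(X+Y)\geq F(X)$ whenever $Y\in\overline\Gamma$. The Newton transformations
$T_{j-1}(X)=\partial\sigma_j/\partial X$, $j\leq k$, are positive definite for
$X\in\Gamma$.

Given a unit vector $e$, let $X'$ be the restriction of the form $X$ to
$e^\perp$. Then
\begin{equation}\label{rankone}
\sigma_j(X+\mu\, e\otimes e)=\sigma_j(X)+\mu\,\sigma_{j-1}(X'),\qquad
\sigma_{j-1}(X')=T_{j-1}(X)(e,e).
\end{equation}
Hence $X\in\Gamma$ implies $X'\in\Gamma_{k-1}^+$. Write $\tr_P$ for the trace
over a hyperplane $P$, and $|X|$ for the Hilbert--Schmidt norm. Since
$2\sigma_2(X)=(\tr X)^2-|X|^2$, we have
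\begin{equation}\label{traces}
|X|\leq\tr X,\qquad \tr_PX\geq0\qquad
\mbox{for all }X\in\overline\Gamma\mbox{ and all }P.
\end{equation}

\begin{lemma}\label{strict}
Suppose $X\in\overline\Gamma$ has a negative eigenvalue. If $Y\geq X$ and
$Y\neq X$, then $Y\in\Gamma$.
\end{lemma}
\begin{proof}
Otherwise $X+\mu\, e\otimes e\in\partial\Gamma$ for some unit vector $e$ and all
small $\mu\geq0$. By (\ref{rankone}), $\sigma_k(X)=0$ and the semidefinite
matrix $T_{k-1}(X)$ is singular. Thus, deleting a suitable eigenvalue of $X$, we
obtain a vector $\hat\lambda\in\R^{n-1}$ with $\sigma_{k-1}(\hat\lambda)=0$, and
then also $\sigma_k(\hat\lambda)=0$. If a polynomial with only real roots has
two consecutive vanishing coefficients, then all its lower coefficients vanish,
by Rolle's theorem. So $\sigma_j(\hat\lambda)=0$ for $j\geq k-1$, and
$\sigma_j(X)=0$ for $j\geq k$. As $\sigma_j(X)\geq0$ for $j<k$, we get
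$\det(X+\mu I)>0$ for all $\mu>0$, a contradiction.
\end{proof}

\begin{lemma}\label{distr}
Let $w$ be a Lipschitz viscosity subsolution of (\ref{PDE}) in a coordinate
chart. Then the second derivatives of $w$ are Radon measures. If $w\in C^1$,
then its mollifications $w^\epsilon$ satisfy $\tr_PW[w^\epsilon]\geq-o(1)$ as
$\epsilon\to0$, uniformly in $P$ and on compact sets.
\end{lemma}
\begin{proof}
Write $W[w]_{ij}=\partial_{ij}w+b_{ij}(x,Dw)$. For a constant covector $\nu$ of
Euclidean length one, let
$a_\nu=g^{-1}-|\nu|_g^{-2}\nu^\sharp\otimes\nu^\sharp\geq0$. Contraction with
$a_\nu$ is the trace over $\ker\nu$. By (\ref{traces}),
$a_\nu^{ij}\partial_{ij}w\geq-C$ locally in the viscosity sense. If $w\in C^1$,
we may replace $-C$ by the continuous function $-a_\nu^{ij}b_{ij}(x,Dw(x))$. For
a linear degenerate elliptic operator with smooth coefficients and continuous
right hand side, viscosity subsolutions are distributional subsolutions
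\cite{Ishii}. So each $a_\nu^{ij}\partial_{ij}w$ is a measure. At each point the
$a_\nu$ span the symmetric matrices, and the first assertion follows.

For the second, mollify the distributional inequality with a kernel
$\eta_\epsilon$. For $a=a_\nu^{ij}$ and $v=\partial_jw$, the commutator is
\[
a\,\partial_i(v*\eta_\epsilon)(x)-\big((a\,\partial_iv)*\eta_\epsilon\big)(x)
=\int v(y)\,\partial_{y^i}\big[(a(y)-a(x))\eta_\epsilon(x-y)\big]\,dy .
\]
The kernel on the right has integral zero and bounded $L^1$ norm, and is
supported in $|y-x|\leq\epsilon$. As $v$ is continuous, the commutator tends to
zero locally uniformly in $x$, and uniformly in $\nu$. Finally
$Dw^\epsilon\to Dw$ locally uniformly.
\end{proof}

\section{An obstruction to $C^1$ regularity}\label{obstruction}
The inequality $\tr_PW\geq0$ was used in \cite{LN} and \cite{LNX} to exclude
closed minimal hypersurfaces, and Fang and Gursky \cite{FG} used admissibility
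to bound the index of critical points. The following is a local form of the
latter argument, which requires only $C^0$ information about $w$.

Let $U=\{|x|<r_1\}$ be a ball with closure in a coordinate chart, let $s=x^1$,
and let $\gamma$ be the segment $|s|\leq r_1/2$ of the $s$-axis, with endpoints
$x_\pm$. Fix $\chi_0\in C_c^\infty(U)$ with $0\leq\chi_0\leq1$ and $\chi_0=1$
for $|x|\leq r_1/2$.

\begin{proposition}\label{noC1}
Let $\kappa>0$ and $\phi\in C^\infty(\overline U)$, and suppose that
\begin{equation}\label{negtrace}
\tr_PW_g[\phi+\tau\chi_0]<0\quad\mbox{on }\overline U,
\mbox{ for all hyperplanes $P$ and }0\leq\tau\leq3\kappa.
\end{equation}
Then (\ref{PDE}) has no $C^1$ viscosity subsolution $w$ for which $z=w-\phi$
satisfies, in $\overline U$,
\begin{equation}\label{shape}
\begin{gathered}
z>-\kappa\ \mbox{ on }\gamma,\qquad z(x_\pm)>2\kappa,\\
z<\kappa\ \mbox{ on }\{s=0\},\qquad
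z<-2\kappa\ \mbox{ on }\{s=0,\ |x|\geq r_1/2\}.
\end{gathered}
\end{equation}
\end{proposition}
\begin{proof}
Suppose there is one. By Lemma \ref{distr} we may replace $w$ by a smooth
function which satisfies (\ref{shape}) and
\begin{equation}\label{postrace}
\tr_P\big(W[w]-W[\phi+\tau\chi_0]\big)>0
\qquad\mbox{for all }P\mbox{ and }0\leq\tau\leq3\kappa.
\end{equation}
Take a smooth $\Theta\geq0$ on $U$ which vanishes near the support of $\chi_0$
and tends to infinity at $\partial U$. Let $c\in(-2\kappa,-\kappa)$ be a regular
value of $z-\Theta$, and put
\[
Z_\tau=z-\Theta-c-\tau\chi_0,\qquad\Omega_\tau=\{Z_\tau>0\},\qquad
K_\tau=\{Z_\tau\geq0\}.
\]
These sets decrease with $\tau$, and $K_\tau$ is compact. By (\ref{shape}),
$x_\pm\in\Omega_\tau$ for all $\tau\in[0,3\kappa]$, the segment $\gamma$ lies in
$\Omega_0$, and $\Omega_{3\kappa}$ misses $\{s=0\}$. The set of $\tau$ for which
$x_\pm$ can be joined in $\Omega_\tau$ is relatively open, so it is an interval
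$[0,\tau^*)$ with $0<\tau^*\leq3\kappa$. Write $Z,\Omega,K$ for the objects at
$\tau^*$. The points $x_\pm$ lie in different components of $\Omega$. They lie in
the same component of $K=\bigcap_{\tau<\tau^*}K_\tau$, because a nested
intersection of compact connected sets is connected.

We claim that every $y\in K$ belongs to $\overline\Omega$ and has an open
neighborhood $V$ with $V\cap\Omega$ connected. Granting this, the component of
$\Omega$ containing $V\cap\Omega$ is a locally constant function of $y\in K$,
which is a contradiction.

The claim is clear unless $Z(y)=0$ and $dZ(y)=0$. In that case $y$ is in the
support of $\chi_0$, by the choice of $c$. So $w$ and $\phi+\tau^*\chi_0$ have
the same gradient at $y$, and (\ref{postrace}) says that $\nabla^2Z(y)$ has
positive trace on every hyperplane. It therefore has at least two positive
eigenvalues. Choose coordinates $(\xi,\xi')\in\R^2\times\R^{n-2}$ centered at
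$y$, and $V=\{|\xi|<\epsilon,\ |\xi'|<\epsilon'\}$, such that $Z$ is strictly
convex in $\xi$ on $V$ and positive on the connected set
$V\cap\{|\xi|>\epsilon/2\}$. From each point of $V\cap K$ there is a ray in the
$\xi$-plane along which $Z$ strictly increases inside $V$, and this ray meets
that connected set. The claim follows.
\end{proof}

\section{Corrugation}\label{corrugation}
In this section we lower the $\sigma_k$-curvature to a prescribed level by a
$C^1$-small change of metric. The method is the corrugation technique of Nash
and Gromov \cite{Gromov}; compare Lohkamp's results for scalar curvature
\cite{Lohkamp}. We begin with the algebra.

Fix a smooth function $c$ on $\R/\mathbf Z$ with $|c|\leq1$,
$c(\vartheta+\frac12)=-c(\vartheta)$, and $c=1$ on $[0,\frac14]$. For a unit
vector $e$ define the open convex cone
\[
\mathcal D=\Gamma+\R\,e\otimes e ,
\]
and for $a>0$ let $m(X,a)=\inf\{\mu:F(X+\mu\,e\otimes e)\geq a\}$. Since
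$\{F\geq a\}$ is closed and convex, $m$ is convex in $X$. It is lower
semicontinuous in $(X,a,e)$, and $m\geq-\tr X$. It equals $+\infty$ outside
$\mathcal D$, while (\ref{rankone}) gives
\[
m(X,a)=\frac{a^k-\sigma_k(X)}{\sigma_{k-1}(X')}\qquad\mbox{on }\mathcal D .
\]
On $\mathcal D$, therefore, $m$ is smooth, $\partial_am>0$, and
$F(X+m\,e\otimes e)=a$.

\begin{lemma}\label{loop}
Let $Y$ be a symmetric matrix with $|Y|=1$, $\tr Y=0$ and $Ye=0$. Let
$X\in\Gamma$, $0<a<F(X)$ and $0\leq\tau\leq1$. There are $\beta\geq0$,
$a'\in[a,F(X)]$, and a smooth function $\mu$ on $\R/\mathbf Z$ of mean zero, all
depending smoothly on $(X,a,\tau,e,Y)$, such that
\[
X(\vartheta)=X+\beta c(\vartheta)Y+\mu(\vartheta)\,e\otimes e
\quad\mbox{satisfies}\quad F(X(\vartheta))\equiv a'.
\]
If $\tau=0$ then $\beta=0$ and $\mu=0$, and if $\tau=1$ then $a'=a$. Moreover:
\begin{itemize}
\item[(a)] $\tr X(\vartheta)\leq4\tr X$;
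\item[(b)] $\beta^2\leq4\sigma_2(X)$;
\item[(c)] if $k\geq3$, then $\beta\leq\tr X'$;
\item[(d)] $\beta\to0$ as $F(X)/a\to1$, uniformly in $\tau,e,Y$ and for $X$ in
compact subsets of $\Gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Phi(\beta,a)=\int_0^1m(X+\beta c(\vartheta)Y,a)\,d\vartheta$. This is even
and convex in $\beta$. It is smooth on the open interval where
$X\pm\beta Y\in\mathcal D$, and it tends to $+\infty$ at the ends of that
interval. Indeed, $m\geq-\tr X$, and $c$ takes each of the values $\pm1$ on a set
of measure at least $1/4$; at a finite end use lower semicontinuity, and at an
infinite end use $m\geq|\beta c|-|X|-\tr X$, which follows from (\ref{traces}).

Since $\Phi(0,a)<0$, there is a unique $\beta^*>0$ with $\Phi(\beta^*,a)=0$, and
$\partial_\beta\Phi>0$ there. Put $\beta=\tau\beta^*$. Then
\[
\Phi(\beta,a)\leq0=\Phi(0,F(X))\leq\Phi(\beta,F(X)).
\]
As $\partial_a\Phi>0$, there is a unique $a'\in[a,F(X)]$ with
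$\Phi(\beta,a')=0$. Set $\mu=m(X+\beta cY,a')$. Smoothness follows from the
implicit function theorem, and the cases $\tau=0,1$ are immediate.

By convexity $\mu$ attains its maximum where $c=1$ or where $c=-1$. Since it has
mean zero and $\mu\geq-\tr X$, we get $\mu\leq3\tr X$, which is (a). Expanding
$2\sigma_2=\tr^2-|\cdot|^2$ and integrating,
\[
0<\int_0^12\sigma_2(X(\vartheta))\,d\vartheta
=2\sigma_2(X)-\beta^2\int_0^1c^2\,d\vartheta ,
\]
which gives (b). If $k\geq3$, then $X'\pm\beta Y'\in\Gamma_2^+$, so
$|X'\pm\beta Y'|\leq\tr X'$, and (c) follows.

For (d), note that a positive level set of $F$ contains no segment. Otherwise the
polynomial $\sigma_k$ would be a positive constant on a whole line, and that line
would lie in $\Gamma$, contrary to (\ref{traces}). Hence $m(X+\beta Y,F(X))$ is
strictly convex in $\beta$ where it is finite, and $\Phi(\beta_0,F(X))>0$ for
every $\beta_0>0$. By lower semicontinuity and compactness, $\Phi(\beta_0,a)>0$
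once $F(X)/a$ is close to $1$, and then $\beta^*<\beta_0$.
\end{proof}

Now fix a metric $g$, and smooth functions $\chi_1,\dots,\chi_N:M\to[0,1]$, each
supported in a coordinate chart, such that the sets $\{\chi_i=1\}$ cover $M$. Let
$\theta_i$ be the first coordinate of the $i$th chart, and
$e_i=d\theta_i/|d\theta_i|$. Since $n\geq3$, the chart carries a smooth
trace-free symmetric tensor $Y_i$ with $|Y_i|=1$ and $Y_ie_i=0$.

\begin{proposition}\label{corr}
Let $W$ be a smooth symmetric tensor, $a>0$ a smooth function, $\epsilon>0$, and
$D=\{F(W)>a\}$. For large $\lambda$ there are metrics $g_\lambda=g+h_\lambda$,
smooth functions $v_\lambda$, and symmetric tensors $E_\lambda,S_\lambda$ with the
following properties. As $\lambda\to\infty$, the tensors $E_\lambda,S_\lambda$
stay bounded, $h_\lambda,v_\lambda$ stay bounded in $C^2$ and tend to zero in
$C^1$, and
\begin{equation}\label{effect}
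W_{g_\lambda}[u]=W_g[u]+E_\lambda+o(1),\qquad
W_{g_\lambda}[u+v_\lambda]=W_g[u]+S_\lambda+o(1),
\end{equation}
uniformly over functions $u$ with a given gradient bound. Outside $D$ we have
$E_\lambda=S_\lambda=0$, while
\begin{equation}\label{level}
a\leq F(W+S_\lambda)\leq(1+\epsilon)a,\qquad
|W+S_\lambda|\leq4^N\tr W\qquad\mbox{on }D.
\end{equation}
At points where $\chi_2=\dots=\chi_N=0$,
\begin{equation}\label{Ebound}
\tr E_\lambda=0,\qquad E_\lambda e_1=0,\qquad|E_\lambda|^2\leq4|\sigma_2(W)|.
\end{equation}
\end{proposition}
\begin{proof}
Choose a smooth $\psi:\R\to[0,1]$ equal to $0$ on $(-\infty,1+\epsilon/2]$ and to
$1$ on $[1+\epsilon,\infty)$. Starting from $X_0=W$, define tensors
$X_i(x,\vartheta_1,\dots,\vartheta_i)$ by
\[
X_i=X_{i-1}+\beta_i\,c(\vartheta_i)Y_i+\mu_i\,e_i\otimes e_i ,
\]
applying Lemma \ref{loop} to $X_{i-1}$ with $\tau=\chi_i\,\psi(F(X_{i-1})/a)$.
Where $\tau=0$ we put $\beta_i=\mu_i=0$. Everything is smooth, $\beta_i$ does not
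depend on $\vartheta_i$, and $\mu_i$ has mean zero in $\vartheta_i$. Outside $D$
nothing changes. On $D$ we have $a\leq F(X_i)\leq F(X_{i-1})$ and
$|X_i|\leq\tr X_i\leq4^i\tr W$, and $F(X_i)\leq(1+\epsilon)a$ wherever
$\chi_i=1$.

Let $H_i$ and $V_i$ be the periodic solutions, with mean zero in $\vartheta_i$, of
\[
|d\theta_i|^2\,\partial^2_{\vartheta_i}H_i=2(n-2)\beta_i\,c(\vartheta_i)Y_i,
\qquad|d\theta_i|^2\,\partial^2_{\vartheta_i}V_i=\mu_i .
\]
Substitute $\vartheta_i=\lambda^i\theta_i(x)$ for every $i$. This makes sense on
all of $M$, since nothing depends on $\vartheta_i$ outside the support of
$\chi_i$. Set
\[
h_\lambda=\sum_i\lambda^{-2i}H_i,\quad v_\lambda=\sum_i\lambda^{-2i}V_i,\quad
E_\lambda=\sum_i\beta_i\,c(\vartheta_i)Y_i,\quad S_\lambda=X_N-W.
\]
Then $h_\lambda$ and $v_\lambda$ are $O(\lambda^{-1})$ in $C^1$, and
\begin{equation}\label{hess}
\begin{split}
\nabla^2h_\lambda&=2(n-2)\sum_i\beta_i\,c(\vartheta_i)\,e_i\otimes e_i\otimes Y_i
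+O(\lambda^{-1}),\\
\nabla^2v_\lambda&=\sum_i\mu_i\,e_i\otimes e_i+O(\lambda^{-1}).
\end{split}
\end{equation}
For $h$ bounded in $C^2$ and tending to zero in $C^1$,
\[
2(Ric_{g+h}-Ric_g)_{ab}=\nabla^l\nabla_ah_{lb}+\nabla^l\nabla_bh_{la}
-\Delta h_{ab}-\nabla_a\nabla_b\tr h+o(1).
\]
Because $\tr Y_i=0$ and $Y_ie_i=0$, only the Laplacian contributes. So
$Ric_{g_\lambda}=Ric_g-(n-2)E_\lambda+o(1)$, the scalar curvature changes by
$o(1)$, and $A_{g_\lambda}=A_g-E_\lambda+o(1)$. This proves (\ref{effect}).
We have already checked (\ref{level}), and (\ref{Ebound}) follows from Lemma
\ref{loop}(b).
\end{proof}

\section{Barriers}\label{barriers}
In this section $B=-A_g$, and we assume that
\begin{equation}\label{sub}
F(B)>f\quad\mbox{on }M.
\end{equation}
Fix $p\in M$ and normal coordinates $x$ at $p$. Write $s=x^1$,
$ds^2=ds\otimes ds$ and $U_r=\{|x|<r\}$. The notations $X'$ and $\mathcal D$ refer
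to $e=ds/|ds|$.

Let $\zeta$ be a smooth function on $M$ equal to $|x|^2$ near $p$. Since
$\nabla\zeta(p)=0$ and $\nabla^2\zeta(p)=2g$, we can fix $R$ so small that
$\frac12\leq|ds|\leq2$ on $U_{2R}$ and, whenever $|\nabla u|\leq1$ and
$0<\eta\leq1$,
\begin{equation}\label{zeta}
W[u+\eta\zeta]-W[u]\geq
\begin{cases}\eta g&\mbox{on }U_R,\\-C_1\eta g&\mbox{on }M.\end{cases}
\end{equation}
Choose the cutoff functions of Section \ref{corrugation} so that $\theta_1=s$ and
$\chi_2=\dots=\chi_N=0$ on $U_R$. This can be done with $N$ depending only on $M$:
multiply a fixed family by a function which is $0$ on $U_R$ and $1$ outside
$U_{3R/2}$, and add a function $\chi_1\in C_c^\infty(U_{2R})$ equal to $1$ on
$U_{3R/2}$.

The set $\mathcal K=\{X:|X|\leq4^N\max\tr B,\ F(X)\geq\min f\}$ is a compact
subset of $\Gamma$. So there is a function $\varpi(\eta)\geq0$, tending to zero
with $\eta$, such that
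\begin{equation}\label{modulus}
F(X-C_1\eta I)\geq(1-\varpi(\eta))F(X)\qquad\mbox{for }X\in\mathcal K.
\end{equation}
Finally fix $\chi\in C_c^\infty(U_R)$ with $0\leq\chi\leq1$ and $\chi=1$ on
$U_{R/2}$.

We now choose small parameters $\delta,l,r,\rho$, in this order, with
$l,r,\rho\leq\delta<R/2$. Constants denoted by $C$, and those implied in
$O(\delta^j)$, do not depend on them. All smallness conditions on $\delta$, here
and in Section \ref{proofmain}, involve only the data fixed so far; one of them is
$\varpi(\delta^2)\leq\frac12$.

Given $\delta$, take $\omega_0\in C_c^\infty(\{|y|<1\})$ with
$0\leq\omega_0\leq1$, $\omega_0=1$ near $0$, and
\[
|y||D\omega_0|+|y|^2|D^2\omega_0|\leq\delta^3 ;
\]
a slowly varying function of $\log|y|$ will do. Put $\omega(x)=\omega_0(x/r)$ and
\begin{align*}
b&=\delta\chi\sqrt{s^2+l^2}
-\tfrac12\,\omega\,\Big(B_{ij}(p)x^ix^j+\tfrac14\delta^2|x|^2\Big),\\
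\overline w&=b+\chi\sqrt{\delta^2s^2+\rho^2},\qquad
a=fe^{2\overline w},\qquad D=\{F(W[\overline w])>a\}.
\end{align*}
The function $\overline w$ is smooth and supported in $U_R$, and
$|\overline w|+|\nabla\overline w|\leq C\delta$. In particular
$a\leq a_1:=2\max f$. Outside $U_r$ the tensor $W[\overline w]$ is the sum of
$B+O(\delta)$ and a nonnegative multiple of $ds^2$. By (\ref{sub}), for small
$\delta$,
\begin{equation}\label{outside}
M\setminus U_r\subset D.
\end{equation}

Next choose $l$ so small that $\Lambda=\delta/l\geq1$ satisfies
\begin{equation}\label{Lambda}
F\big(\tfrac18\delta^2g+(\Lambda-1)ds^2\big)\geq a_1\qquad\mbox{on }U_R,
\end{equation}
which is possible by (\ref{rankone}). As $r\to0$ we have, on $\overline U_r$,
$\nabla b=o(1)$, $\nabla^2s=o(1)$ and
\[
\nabla^2b+B=(1-\omega)B-\tfrac14\delta^2\omega g+\Lambda\,ds^2+O(\delta^3)+o(1).
\]
We may therefore fix $r\leq\delta/(20\Lambda)$ so small that, on $\overline U_r$,
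for every smooth $\varphi(s)$ with $|\varphi'|\leq1$,
\begin{equation}\label{model}
\begin{split}
W[b+\varphi(s)]={}&(1-\omega)B
+\big(\tfrac12\varphi'^2-\tfrac14\delta^2\omega\big)g\\
&+(\Lambda+\varphi''-\varphi'^2)\,ds^2+O(\delta^3).
\end{split}
\end{equation}
For $x\in\overline U_r$ and $q\in[-1,1]$ let $Q(x,q)=W[b+q\delta s](x)$. This does
not depend on $\rho$. Since $\frac12(\frac9{10})^2-\frac14>\frac18$, (\ref{Lambda})
and (\ref{model}) give
\begin{equation}\label{Qgood}
F(Q(x,q))\geq a_1\ \mbox{ if }|q|\geq\tfrac9{10},\qquad
F(Q(x,q)+\delta^2g)\geq a_1\ \mbox{ for all }q.
\end{equation}
On $\overline U_r$ we have the exact formula
\begin{equation}\label{Wbar}
W[\overline w]=Q(x,\bar q)+J\,ds^2,\quad
\bar q=\frac{\delta s}{\sqrt{\delta^2s^2+\rho^2}},\quad
J=\frac{\delta^2\rho^2}{(\delta^2s^2+\rho^2)^{3/2}}.
\end{equation}
For later use we note that the descriptions of $W[\overline w]$ inside and outside
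$U_r$ yield
\begin{equation}\label{tangential}
\tr W[\overline w]'\leq\tr B'+C\delta\qquad\mbox{on }U_R.
\end{equation}

The function $\overline w$ will be the upper barrier. Near $p$ its derivative in
$s$ passes through small values, at which $W[\overline w]\notin\Gamma$. The lower
barrier jumps over these slopes.

\begin{proposition}\label{lower}
Fix $\delta,l,r$ as above, and let $\eta>0$. For all small $\rho$ there is a
continuous function $\underline w$ on $M$ such that
\[
\overline w-\rho\leq\underline w\leq\overline w\ \mbox{ on }M,\qquad
\underline w=\overline w\ \mbox{ on }D,
\]
and at each $x\notin D$ a smooth function $T_x$ touches $\underline w$ from below
and satisfies
\[
|\nabla T_x|\leq1,\qquad F(W[T_x]+\eta g)\geq a_1\qquad\mbox{at }x.
\]
For fixed $\rho$, the Hessians $\nabla^2T_x(x)$ are bounded independently of $x$.
\end{proposition}
\begin{proof}
We use an orthonormal frame with first covector $e$, so that $\mathcal D$ is a
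fixed cone of matrices. In $\overline U_r\times[-1,1]$, the closure of
$\{Q\in\mathcal D\}$ is disjoint from the closed set
$\{Q+\frac\eta2g\notin\mathcal D\}$. Choose a smooth function $\Pi(x,q)$ with
values in $[0,2]$, independent of $\rho$, equal to $0$ on the first set and to $2$
on the second. By (\ref{Qgood}), $\Pi=0$ for $|q|\geq\frac9{10}$. On
$\overline U_r$ define
\[
G(x,q)=b+q\delta s+\rho\sqrt{1-q^2}-\rho\,\Pi(x,q),\qquad
\underline w(x)=\max_{|q|\leq1}G(x,q).
\]
Without the term $\Pi$ the maximum would be $\overline w$, attained at $q=\bar q$.
Thus $\underline w\leq\overline w$. If $x\in D$, then $Q(x,\bar q)\in\mathcal D$ by
(\ref{Wbar}), so $\underline w(x)=\overline w(x)$. By (\ref{outside}) we may extend
$\underline w$ continuously by $\overline w$ outside $U_r$. Taking $q=\pm1$ gives
$\underline w\geq b+\delta|s|\geq\overline w-\rho$ on $\overline U_r$.

Let $x\notin D$, so that $x\in U_r$, and let $q$ attain the maximum at $x$. If
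$|q|\geq\frac9{10}$, take $T_x=G(\cdot,q)$. Then $W[T_x]=Q(\cdot,q)$, and
(\ref{Qgood}) applies.

Suppose $|q|<\frac9{10}$. We have $\Pi(x,q)<2$, since otherwise
$G(x,q)<b+\delta|s|$. Hence $Q(x,q)+\frac\eta2g\in\mathcal D$, and
$Q(x,q)+\frac34\eta g$ lies in a compact subset of $\mathcal D$ which does not
depend on $x$, $q$ or $\rho$. The function $m(\cdot,a_1)$ of Section
\ref{corrugation} is bounded on that subset. For $y$ near $x$ put
\[
T_x(y)=G\big(y,\ q+\rho^{-1/2}(s(y)-s(x))\big).
\]
This touches $\underline w$ from below at $x$. At $(x,q)$ we have $G_q=0$,
$dG_q=\delta\,ds+O(\rho)$ and $G_{qq}=O(\rho)$, with constants which may now depend
on $\delta,l,r,\eta$. Therefore, at $x$,
\[
dT_x=db+q\delta\,ds+O(\rho),\qquad
W[T_x]=Q(x,q)+\big(2\delta\rho^{-1/2}+O(1)\big)ds^2+O(\rho^{1/2}).
\]
For small $\rho$ the last term is at least $-\frac\eta4g$, and the coefficient of
$e\otimes e$ exceeds the bound for $m(\cdot,a_1)$. The conclusions follow.
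\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}
\subsection{Proof of (i)}
The statement is conformally invariant, so we may assume $A_g\in\Gamma_k^-$.
After multiplying $g$ by a small constant, (\ref{sub}) holds. Fix $\delta,l,r$ as
in Section \ref{barriers}, and $r_1<r$ such that $\omega=1$ on
$\overline U_{r_1}$. We will choose $\kappa$, then $\epsilon$ and $\eta$, then
$\rho$, and finally $\lambda$.

Apply Proposition \ref{corr} to $W=W[\overline w]$ and $a=fe^{2\overline w}$, and
drop the subscript $\lambda$ from $v,E,S$. Let $g'$ be any metric with
$\|g'-g_\lambda\|_{C^2}\leq1/\lambda$. Then (\ref{effect}) also holds for $g'$. We
show that for large $\lambda$ every such $g'$ lies in $\mathcal A_k$ and admits no
$C^1$ viscosity solution. This gives $g_\lambda\in\mathcal N_{k,f}$, and (i)
follows because $g_\lambda\to g$ in $C^{1,\alpha}$ by interpolation.

Below, $o(1)$ refers to $\lambda\to\infty$ with all other parameters fixed. The
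tensors which occur are then bounded, so replacing $g'$ by $g$ in $F$ or in a trace
causes an error $o(1)$. Outside $U_R$ we have $\overline w=0$, so (\ref{level})
gives $W+S\in\mathcal K$ there. Together with (\ref{zeta}) and (\ref{modulus}) this
shows that, for $0<\eta\leq1$,
\begin{equation}\label{onD}
F\big(W[\overline w+\eta\zeta]+S\big)\geq(1-\varpi(\eta))\,a\qquad\mbox{on }D.
\end{equation}

\emph{Step 1: admissibility.} Outside $D$ we have $S=0$, and (\ref{zeta}),
(\ref{Qgood}), (\ref{Wbar}) give $F(W[\overline w+\delta^2\zeta])\geq a_1$. Using
(\ref{onD}) with $\eta=\delta^2$, we find
\[
F_{g'}\big(W_{g'}[\overline w+\delta^2\zeta+v]\big)\geq a/2-o(1)>0
\qquad\mbox{on }M.
\]
Hence $g'\in\mathcal A_k$.

\emph{Step 2: $C^0$ estimate.} Let $w$ be a viscosity solution for $g'$. At a point
where $w-\overline w-v$ attains its maximum $m_+$, the definition of subsolution
and (\ref{level}) give
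\[
a\,e^{2(m_++v)}\leq F_{g'}\big(W_{g'}[\overline w+v]\big)\leq(1+\epsilon)a+o(1).
\]
So $w\leq\overline w+\epsilon+o(1)$.

Next let $w-\underline w-\eta\zeta-v$ attain its minimum $m_-$ at $x$. Put
$T=\overline w$ if $x$ is in the open set $D$, and $T=T_x$ otherwise. Then
$T+\eta\zeta+v+m_-$ touches $w$ from below at $x$. Using (\ref{onD}) in the first
case, and Proposition \ref{lower} with (\ref{zeta}) in the second, we get at $x$
\[
(1-\varpi(\eta))a-o(1)\leq F_{g'}\big(W_{g'}[T+\eta\zeta+v]\big)
\leq fe^{2w}\leq a\,e^{2(m_-+\eta\zeta+v)}.
\]
So $w\geq\overline w-\rho+\frac12\log(1-\varpi(\eta))-C\eta-o(1)$. Consequently,
given $\kappa>0$, we can choose $\epsilon,\eta$, then $\rho<\kappa/4$, so that for
all large $\lambda$ every viscosity solution satisfies
\begin{equation}\label{close}
|w-\overline w|<\kappa/2\qquad\mbox{on }M.
\end{equation}

\emph{Step 3: the obstruction.} On $\overline U_{r_1}$ let
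\[
\phi=b+\varphi(s)+\frac{\delta^2}{32}|x|^2,\qquad
\varphi(s)=-\Lambda s^2-\frac1{10}\sqrt{\delta^2s^2+\rho^2}.
\]
Then $|\varphi'|\leq\delta/5$ and $\varphi''=-2\Lambda-J/10$. The last term of
$\phi$ adds $\frac1{16}\delta^2g+O(\delta^3)$ to (\ref{model}). Since $\omega=1$
and $-\frac14+\frac1{16}+\frac1{50}<-\frac18$, for small $\delta$ we obtain
\[
W[\phi]\leq-\tfrac18\delta^2g-L\,e\otimes e,\qquad
L=(\Lambda+J/10)|ds|^2\geq\frac{\Lambda+J}{40}.
\]
On the same ball $W[\overline w]=(\Lambda+J)ds^2+O(\delta^2)$, so
$|\sigma_2(W[\overline w])|\leq C\delta^2(\Lambda+J)$. As $\Lambda\geq1$,
(\ref{Ebound}) gives $|E|\leq C\delta(\Lambda+J)\leq L$ for small $\delta$. If $P$
has unit normal $\nu$, then $\tr E=0$ and $Ee=0$ imply
\[
\tr_P(E-L\,e\otimes e)=-E(\nu,\nu)-L\big(1-\langle\nu,e\rangle^2\big)\leq0.
\]
Hence $\tr_P(W[\phi]+E)\leq-\delta^2/4$.

Let $\chi_0$ be as in Section \ref{obstruction}. Choose
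$\kappa\leq\delta^2r_1^2/400$ so small that replacing $\phi$ by $\phi+\tau\chi_0$,
$0\leq\tau\leq3\kappa$, changes $\tr_PW$ by at most $\delta^2/8$. This choice does
not depend on $\epsilon,\eta,\rho$, because the change involves $\phi$ only through
its gradient, and $|\nabla\phi|\leq1$. By (\ref{effect}), condition
(\ref{negtrace}) holds for $g'$ when $\lambda$ is large. Finally,
\[
\overline w-\phi=\frac{11}{10}\sqrt{\delta^2s^2+\rho^2}+\Lambda s^2
-\frac{\delta^2}{32}|x|^2 .
\]
This is at least $\delta|s|$ on $\gamma$, and at most
$\kappa/2-\delta^2|x|^2/32$ on $\{s=0\}$. With (\ref{close}), it follows that every
viscosity solution satisfies (\ref{shape}). By Proposition \ref{noC1}, none is
$C^1$. \qed

\subsection{Proof of (ii)}
Let $k\geq3$ and $g\in\mathcal S_{k,f}$. By conformal invariance we may assume
$F(B)=f$, where $B=-A_g$. Fix $\tau>0$, a point $p$, and a unit covector $e$ at $p$.
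We first make $\tr B'$ small at $p$, while changing $F(B)$ very little. For
$\mu\geq0$ let
\[
X(\mu)=f(p)\,\frac{B(p)+\mu\,e\otimes e}{F(B(p)+\mu\,e\otimes e)}.
\]
Then $X(0)=B(p)$ and $F(X(\mu))=f(p)$. The denominator tends to infinity with
$\mu$, so $\tr X(\mu_0)'\leq\tau$ for some $\mu_0$. In normal coordinates choose
$\omega_j\in C_c^\infty(U_{1/j})$ with values in $[0,1]$, equal to $1$ near $p$,
and with $|x||D\omega_j|+|x|^2|D^2\omega_j|\leq1/j$. Put
\[
u_j=\tfrac12\big(X(\mu_0\omega_j(x))-X(0)\big)_{ab}\,x^ax^b .
\]
As $j\to\infty$ we have $u_j\to0$ in $C^1$. Also $W[u_j]=X(\mu_0\omega_j)+o(1)$ on
$U_{1/j}$, and $W[u_j]=B$ elsewhere. So there are constants $c_j\to0$ such that the
metrics $g_j=e^{2(u_j-c_j)}g$, with $B_j=-A_{g_j}$, satisfy
\[
f<F_{g_j}(B_j)\leq(1+o(1))f,\qquad\sup_j\max_M|B_j|<\infty,\qquad
\tr B_j'(p)\leq2\tau
\]
for large $j$.

Carry out the proof of (i) for $g_j$, with $ds$ parallel to $e$ at $p$. We estimate
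the amplitudes $\beta_i$ in the proof of Proposition \ref{corr}. Outside $U_R$ we
have $W=B_j$ and $a=f$. There each $X_{i-1}$ lies in a compact subset of $\Gamma$
which is independent of $j$, and $F(X_{i-1})/a\leq1+o(1)$. By Lemma \ref{loop}(d) we
can fix $j$, before any of the other parameters, so large that all
$\beta_i\leq\tau$ outside $U_R$ and $|u_j-c_j|\leq1$.

Inside $U_R$ only $\beta_1$ can be nonzero. Choose $R$ so small that
$\tr B_j'\leq3\tau$ on $U_R$, and then $\delta$ so small that (\ref{tangential})
gives $\tr W[\overline w]'\leq4\tau$. By Lemma \ref{loop}(c), $\beta_1\leq4\tau$.

Now (\ref{hess}) gives $|\nabla^2h_\lambda|\leq8(n-2)N\tau+o(1)$ with respect to
$g_j$, while $h_\lambda\to0$ in $C^1$. For large $\lambda$ the metric
$g+e^{-2(u_j-c_j)}h_\lambda$ is conformal to $g_j+h_\lambda$, so it lies in
$\mathcal N_{k,f}$, and its $C^2$ distance from $g$ is at most $C(n)N\tau$. As
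$\tau$ is arbitrary, $g$ is in the closure of $\mathcal N_{k,f}$. Thus
$\mathcal S_{k,f}$ is contained in the boundary of the open set
$\mathcal N_{k,f}$, which is nowhere dense. \qed

\medskip
Theorem \ref{det} is the case $k=n$, $f=1$. Indeed, suppose $A_g<0$ and
$\tilde g=e^{2w}g$ has $\det(A_{\tilde g})$ constant. At a minimum of $w$ we have
$A_{\tilde g}<0$. So the constant is nonzero, $A_{\tilde g}<0$ everywhere by
connectedness, and a multiple of $\tilde g$ solves (\ref{PDE}) with $f=1$.

\subsection{Proof of (iii)}
Assume (\ref{sub}) with $f$ a small constant, and follow the proof of (i) without
corrugating: take $g_\lambda=g$, $v=0$ and $E=S=0$. After choosing $\epsilon$ and
$\rho$, take a smooth $\tilde f>0$ such that $\tilde a=\tilde fe^{2\overline w}$
satisfies
\[
\tilde a\leq\max\{F(W[\overline w]),a\}\leq(1+\epsilon)\tilde a.
\]
Then $F(W[\overline w])\leq(1+\epsilon)\tilde a$ on $M$, inequality (\ref{onD})
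holds with $\tilde a$ in place of $a$, and $\tilde a\leq a_1$ outside $D$. These are
the properties used in Step 2, so (\ref{close}) holds for viscosity solutions with
right hand side $\tilde f$. Step 3 is unchanged, and
$g\in\mathcal N_{k,\tilde f}$. \qed

\section{Proof of Theorem \ref{limit}}\label{prooflimit}
We prove that Lipschitz solutions are twice differentiable almost everywhere, and
then apply Savin's small perturbation theorem. This is the scheme of Shankar and
Yuan \cite{SY} for Hessian equations, and its second half was carried out for
(\ref{PDE}) in \cite{JWu}. The ingredient needed for general $k$ is a scale
invariant H\"older estimate, which we obtain from Lemma \ref{strict} by the method
of Ishii and Lions \cite{IL}. In this section $U_r$ is the ball of radius $r$ about
$0\in\R^n$.

\begin{lemma}\label{holder}
There are $\epsilon_0>0$ and $C$, depending only on $n$ and $k$, with the following
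property. Let $\Sigma$ be a continuous field of symmetric matrices on
$\overline U_1$ with $|\Sigma-I|\leq\epsilon_0$. Let $v\in C(\overline U_1)$ with
$|v|\leq1$. Suppose that $\Sigma D^2\varphi\,\Sigma+I\in\overline\Gamma$ wherever
$\varphi$ touches $v$ from above in $U_1$, and
$\Sigma D^2\varphi\,\Sigma-I\notin\Gamma$ wherever $\varphi$ touches $v$ from below.
Then $|v(x)-v(0)|\leq C|x|^{1/2}$.
\end{lemma}
\begin{proof}
It suffices to show that $v(x)-v(y)-L|x-y|^{1/2}-2|x|^2-2|y|^2\leq0$ for suitable
$L$ and $\epsilon_0$. If not, there is a sequence of counterexamples with
$L\to\infty$ and $\epsilon_0\to0$. In each, the positive maximum is attained at
interior points with $0<|x-y|\leq4/L^2$. So $\Lambda=L|x-y|^{-3/2}\to\infty$. With
$e=(x-y)/|x-y|$, the Hessian of $L|\cdot|^{1/2}$ at $x-y$ is
$Z=\Lambda(\frac12I-\frac34e\otimes e)$. The theorem on sums
\cite[Theorem 3.2]{CIL}, with parameter $1/(8\Lambda)$, gives matrices $X,Y$ with
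\[
-9\Lambda I\leq\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\leq
\begin{pmatrix}\tilde Z&-\tilde Z\\-\tilde Z&\tilde Z\end{pmatrix},
\qquad\tilde Z=Z+\frac{Z^2}{4\Lambda},
\]
\[
\Sigma(x)(X+4I)\Sigma(x)+I\in\overline\Gamma,\qquad
\Sigma(y)(Y-4I)\Sigma(y)-I\notin\Gamma.
\]
Thus $X\leq Y$, $|X|+|Y|\leq C\Lambda$, $X(e,e)\leq-\Lambda/5$ and
$Y(e,e)\geq\Lambda/5$. Divide by $\Lambda$ and pass to a subsequential limit. We
obtain distinct matrices $X_0\leq Y_0$ such that $X_0\in\overline\Gamma$ has a
negative eigenvalue and $Y_0\notin\Gamma$. This contradicts Lemma \ref{strict}.
\end{proof}

\begin{proposition}\label{twice}
A Lipschitz viscosity solution $w$ of (\ref{PDE}) has a second order Taylor
expansion at almost every point.
\end{proposition}
\begin{proof}
By Lemma \ref{distr}, $Dw$ has locally bounded variation, so it is differentiable
in the $L^1$ sense almost everywhere \cite[Section 6.1]{EG}. Take such a point as
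the origin, with $g_{ij}(0)$ the identity. There is a quadratic polynomial $P$ such
that $u=w-P$ satisfies $u(0)=0$ and $\avg_{U_r}|Du|=o(r)$. Integrating along rays,
$\avg_{U_r}|u|=o(r^2)$.

Let $\Sigma=(g^{ij})^{1/2}$. Functions touching $u$ have bounded gradient at the
point of contact. So there is $C_0$ such that, near the origin,
$\Sigma D^2\varphi\,\Sigma+C_0I\in\Gamma$ when $\varphi$ touches $u$ from above, and
$\Sigma D^2\varphi\,\Sigma-C_0I\notin\Gamma$ when it touches from below. For small
$r$ and $x\in U_r$, Lemma \ref{holder} applies to
\[
v(y)=\frac{u(x+ry)}{\sup_{U_{2r}}|u|+C_0r^2}.
\]
Comparing $u(x)$ with its average over the ball of radius $\theta r$ about $x$,
where $0<\theta<1$, we get
\[
|u(x)|\leq C\theta^{-n}\avg_{U_{2r}}|u|
+C\theta^{1/2}\Big(\sup_{U_{2r}}|u|+r^2\Big).
\]
So $d(r)=r^{-2}\sup_{U_r}|u|$ satisfies $d(r)\leq C\theta^{1/2}(d(2r)+1)+o(1)$ as
$r\to0$. If $C\theta^{1/2}\leq\frac12$, iteration shows that $d$ is bounded and
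$\limsup_{r\to0}d(r)\leq2C\theta^{1/2}$. Letting $\theta\to0$ gives
$u=o(|x|^2)$.
\end{proof}

We turn to the solutions $w_t$. Equation (\ref{eqt}) is
\[
F(W^t[w])=fe^{2w},\qquad W^t[w]=W[w]+\frac{1-t}{n-2}\,(\tr W[w])\,g .
\]
Since $A_g\in\Gamma_k^-$ implies $A_g^t\in\Gamma_k^-$, the solution $w_t$ exists for
all $t<1$. Let $t<t'\leq1$, and let $w$ be a viscosity subsolution of the equation
with parameter $t'$. At a maximum of $w-w_t$ we have
$F(W^{t'}[w_t])\geq fe^{2w}>0$. There $\tr W[w_t]>0$, so
$W^t[w_t]\geq W^{t'}[w_t]$, and hence $fe^{2w_t}\geq fe^{2w}$. Thus $w\leq w_t$ on
$M$.

The $C^0$ and $C^1$ estimates of \cite[Propositions 3.1 and 4.1]{GV} are uniform as
$t\to1$ (see also \cite{LN}, \cite{JWu}). So $w_t$ decreases uniformly to a
Lipschitz function $w_1$. By stability under uniform limits $w_1$ is a viscosity
solution of (\ref{PDE}), and by the previous paragraph it is the largest. If
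$g\in\mathcal N_{k,f}$ then $w_1\notin C^1$, so no sequence $w_{t_j}$ with
$t_j\to1$ is bounded in $C^{1,\alpha}$.

It remains to prove smoothness. Savin's theorem \cite[Theorem 1.1]{Savin} concerns a
continuous operator $G(X,\xi,z,y)$, $y\in U_1$, which is nondecreasing in $X$,
vanishes at $(0,0,0,y)$, and is $C^2$ and uniformly elliptic for
$|X|,|\xi|,|z|\leq\delta_0$. It provides $c_0>0$, depending only on $n$, $\alpha$,
$\delta_0$, the ellipticity constants and the $C^2$ bound, such that every viscosity
solution of $G(D^2v,Dv,v,y)=0$ in $U_1$ with $|v|\leq c_0$ satisfies
$\|v\|_{C^{2,\alpha}(U_{1/2})}\leq\delta_0$.

Let $w$ be a Lipschitz viscosity solution of (\ref{PDE}), and suppose
$w=P+o(|x|^2)$ at the origin of a chart. Testing with $P\pm\epsilon|x|^2$ shows that
$W_0=W[P](0)$ satisfies $F(W_0)=f(0)e^{2w(0)}>0$. The substitution
\[
w(ry)=P(ry)+r^2v(y)
\]
turns the equation with parameter $t\leq1$ into an equation
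$G_{r,t}(D^2v,Dv,v,y)=0$ on $U_1$, with $G_{r,t}$ nondecreasing in $X$. This
operator is smooth in all variables, including $(r,t)$, near $(r,t)=(0,1)$ and
$(X,\xi,z)=0$, and $G_{0,1}=F(W_0+X)-F(W_0)$. The implicit function theorem and
Schauder theory give solutions $v_{r,t}$ with zero boundary values, which tend to
zero in $C^{4,\alpha}(\overline U_1)$ as $(r,t)\to(0,1)$. The equation for
$v-v_{r,t}$ then satisfies Savin's hypotheses with uniform constants.

Fix $r$ so small that $r^{-2}\sup_{U_r}|w-P|<c_0/2$, and $|v_{r,t}|<c_0/2$ for $t$
near $1$. Then $w\in C^{2,\alpha}(U_{r/2})$, and $w$ is smooth there by Schauder
theory. If $w=w_1$, the same smallness holds for $w_t$ when $t$ is close to $1$. So
these $w_t$ are bounded in $C^{2,\alpha}(U_{r/2})$, hence in every $C^j(U_{r/4})$,
and they converge smoothly there. By Proposition \ref{twice}, the union of these
neighborhoods is an open set of full measure. \qed

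\section{Remarks on the case $k=2$ and on uniqueness}\label{remarks}
The hypothesis $k\geq3$ in Theorem \ref{main}(ii) enters only through Lemma
\ref{loop}(c). For $k=2$ the square of the amplitude $\beta$ is comparable to the
amount by which $\sigma_2$ is lowered, and this is large near the crease. We have
not determined whether $\mathcal S_{2,f}$ is nowhere dense in the $C^2$ topology.

The source of the singularities is the term $\frac12|\nabla w|^2g$ in (\ref{PDE}).
It allows two slopes to be admissible while the slopes between them are not, as
(\ref{model}) shows. A similar mechanism lies behind Loeper's counterexamples to
regularity in optimal transport \cite{Loeper}, to which Theorem \ref{main}(iii) is
close in spirit.

Li and Nguyen \cite{LN} also asked whether the Lipschitz viscosity solution of
(\ref{PDE}) is unique. We do not settle this, and our proofs do not need it: the
estimate (\ref{close}) applies to every viscosity solution. Nor do we know whether
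the singular set in Theorem \ref{limit} always has Hausdorff dimension at most
$n-1$, the value attained on annuli in \cite{LN}.

\end{document}
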